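# Zeta functions of rational double points and of orbifold surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for the number of ideals of each colength in a split rational double point of any ADE type, in any characteristic, including mixed characteristic. The same formula gives the classes of the Hilbert schemes of points of a Kleinian singularity in the Grothendieck ring of varieties. We also prove a Göttsche formula for an arbitrary finite group acting on a smooth surface. A special case is a conjecture of Gusein-Zade, Luengo and Melle-Hernández. Both results use an elementary recursion that determines the zeta function of every two-dimensional reflexive order of global dimension two.

## 1. Introduction

For a noetherian local ring $R$ with residue field $\mathbb F_q$, put $Z_R(T)=\sum_I T^{\operatorname{length}R/I}$, summed over ideals of finite colength. For a $\mathbb C$-algebra with residue field $\mathbb C$, replace the number of ideals of colength $n$ by the class of the punctual Hilbert scheme in $K_0(\mathrm{Var}_{\mathbb C})$, and replace $q$ by $\mathbb L=[\mathbb A^1]$. If $R$ is regular of dimension two, then
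$$Z_R(T)=\prod_{n\ge1}(1-q^{n-1}T^n)^{-1}\tag{1}$$
by Lustig [Lus] and Ellingsrud–Strømme [ES]. This is the local factor in Göttsche's formula [Gö].

Chan and Lynch [CL], building on [Ly], extended (1) to noncommutative orders that have a "homogeneous slice". They ask what happens for smooth orders in general, and point to Kleinian singularities as the main singular case. We treat both.

### Previous results

*Singular surfaces.* For Kleinian singularities over $\mathbb C$, the generating series of Euler characteristics is known. Type $A$ is due to Dijkgraaf–Sułkowski [DS] and Toda [To]. Gyenge, Némethi and Szendrői [GNS] conjectured a general formula and proved it in types $A$ and $D$. Nakajima [N2] proved it in all types, case by case, using computer calculations in type $E$. To our knowledge, no closed formula was known for the motivic classes or for the point counts.

*Orbifolds.* For $G\subset SL_2$, the fixed loci $\operatorname{Hilb}^n(\mathbb C^2)^G$ are unions of quiver varieties, and their Betti numbers follow from Göttsche's formula. Cyclic reflection groups are also understood; see [Ga]. For other abelian groups one has cell decompositions and periodicity results [GLM, BZ]. Gusein-Zade, Luengo and Melle-Hernández [GLM] conjectured a product formula for the scalar group of order three. Castro and Ross [CR] computed the highest Betti numbers in that case. The idea that Chen–Ruan cohomology should govern the answer for abelian groups is due to P. Johnson (unpublished lectures).

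### Rational double points

Let $\Delta$ be an irreducible root system of type ADE, with rank $\ell$, root lattice $Q$, Weyl group $W$, Weyl vector $\rho$ and Coxeter number $h$. Roots have $|\alpha|^2=2$. Put
$$\kappa=h+1,\qquad \psi(\gamma)=\tfrac{\kappa}{2}|\gamma|^2+(\rho,\gamma),\qquad z=qT,$$
$$C_\Delta(q,T)=\frac1{\prod_{n\ge1}(1-z^n)^{\ell}}\ \sum_{\gamma\in Q}q^{-\psi(\gamma)}\,z^{\kappa^2|\gamma|^2/2}\prod_{\alpha>0}\bigl(1-z^{(\rho+\kappa\gamma,\alpha)}\bigr).$$

A *split rational double point of type* $\Delta$ is a complete normal two-dimensional local ring $R$, with residue field $\mathbb F$, that has a resolution $Y\to\operatorname{Spec}R$ with the following properties: $H^1(\mathcal O_Y)=0$, the exceptional curves are isomorphic to $\mathbb P^1_{\mathbb F}$, and their intersection matrix over $\mathbb F$ is minus the Cartan matrix of $\Delta$.

**Theorem A.** *Let $R$ be a split rational double point of type $\Delta$ with residue field $\mathbb F_q$, of equal or mixed characteristic. Then*
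$$Z_R(T)=C_\Delta(q,T)\prod_{n\ge1}(1-q^{n-1}T^n)^{-1}.$$
*For the complex Kleinian singularity of type $\Delta$, the same formula holds in $K_0(\mathrm{Var}_{\mathbb C})[[T]]$ with $q=\mathbb L$.*

For example, $\mathbb F_q[[x,y,t]]/(xy-t^2)$, and $\mathbb Z_p[[x,y]]/(xy-p^2)$ with $q=p$, have
$$Z_R(T)=\frac{\sum_{n\in\mathbb Z}\bigl(q^{6n^2-n}T^{9n^2}-q^{6n^2+5n+1}T^{(3n+1)^2}\bigr)}{\prod_{n\ge1}(1-q^{n-1}T^n)(1-q^nT^n)}.$$
The coefficient of $T^4$ is $1+q+2q^2+3q^3+2q^4$. This agrees with a direct count: the Hilbert functions $(1,3)$, $(1,2,1)$ and $(1,1,1,1)$ contribute $1$, $q(1+q)(1+q+q^2)$ and $q^3(1+q)$.

Global formulas follow by decomposing subschemes according to their support. Let $X$ be a normal integral two-dimensional scheme of finite type over $\mathbb Z$ whose singularities are split rational double points. A generically smooth semistable curve with split nodes over a ring of integers is an example. With $\zeta^{\rm Serre}_X(s)=\prod_x(1-q_x^{-s})^{-1}$,
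$$\sum_{\mathcal I}|\mathcal O_X/\mathcal I|^{-s}=\prod_{n\ge1}\zeta_X^{\rm Serre}(n(s-1)+1)\prod_{x\text{ singular}}C_{\Delta_x}(q_x,q_x^{-s}).$$
Likewise, write $\mathcal Z_X(T)=\sum_n[\operatorname{Sym}^nX]T^n$. For a complex quasi-projective surface with ADE singularities, Theorem A and [Gö] give
$$\sum_n[\operatorname{Hilb}^nX]T^n=\prod_{n\ge1}\mathcal Z_X(\mathbb L^{n-1}T^n)\prod_{x\text{ singular}}C_{\Delta_x}(\mathbb L,T).$$
Setting $q=1$ gives a uniform, computer-free proof of Nakajima's theorem (§5).

### Orbifolds

The *age* of a matrix of finite order with eigenvalues $e^{2\pi i a_\nu}$, $0\le a_\nu<1$, is $\sum a_\nu$.

Let $V=\mathbb C^2$, let $G\subset GL(V)$ be finite, and put $N=G\cap SL(V)$. Let $\alpha_0,\dots,\alpha_\ell$ be the irreducible representations of $N$, with $\alpha_0$ trivial, and let $\delta$ be the regular representation. Give the representation ring of $N$ the form $(v,v')=\dim\operatorname{Hom}_N(v\otimes(2-V),v')$. For $N\neq1$, McKay's correspondence identifies it with an affine root lattice, whose finite root lattice is $Q=\bigoplus_{i\ge1}\mathbb Z\alpha_i$. For $N=1$ we have $Q=0$. The group $G$ acts on $Q$ by conjugation. Put
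$$\Theta_G(T)=\sum_{\beta\in Q^G}T^{\dim\beta+|N|\,|\beta|^2/2}.$$

**Theorem B.** *(i) For every finite $G\subset GL_2(\mathbb C)$, the $G$-invariant subschemes supported at the origin satisfy*
$$\sum_n[\operatorname{Hilb}^n_0(\mathbb C^2)^G]\,T^n=\Theta_G(T)\prod_{[b]}\ \prod_{j\in\mathbb Z,\ j>\operatorname{age}b}\frac1{1-\mathbb L^{j-1}T^{|G|(j-\operatorname{age}b)}},$$
*where $[b]$ runs over the conjugacy classes of $G$.*

*(ii) Suppose $q\equiv1\pmod{|G|}$. Let $G$ act on a complete regular two-dimensional local ring $O$, trivially on its residue field $\mathbb F_q$, with tangent representation a reduction of $V$. Then the formula in (i), with $\mathbb L=q$, counts the $G$-stable ideals of $O$ by colength.*

*(iii) Let a finite group $G$ act faithfully on a smooth connected quasi-projective complex surface $X$. For $a\in\mathbb Q$ put*
$$I_a=\{(x,b)\in X\times G:\ bx=x,\ \operatorname{age}(b|T_xX)=a\}/G.$$
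*Then*
$$\sum_n[\operatorname{Hilb}^n(X)^G]\,T^n=\prod_{x\in X/G}\Theta_{G_x}(T^{[G:G_x]})\ \prod_a\ \prod_{j\in\mathbb Z,\ j>a}\mathcal Z_{I_a}\bigl(\mathbb L^{j-1}T^{|G|(j-a)}\bigr).$$

For the scalar group of order three, $\Theta_G=1$ and the ages are $0,\frac23,\frac43$. So (i) gives
$$\prod_{i\ge1}\frac1{(1-\mathbb L^{i-1}T^{3i-2})(1-\mathbb L^{i}T^{3i-1})(1-\mathbb L^{i-1}T^{3i})},$$
which is the conjecture of [GLM]. The formula also reproduces the machine computations in [GLM] for the groups $\frac14(1,1)$ and $\frac15(1,2)$.

### Smooth orders

Let $A$ be a module-finite algebra over a complete noetherian commutative local ring. Call $A$ *regular* if it has global dimension two and depth two. This includes every reflexive order of global dimension two over a complete normal two-dimensional local domain. For a simple module $S$, the *Euler form* is
$$\chi(M,S)=\sum_n(-1)^n\dim_{\operatorname{End}S}\operatorname{Ext}^n_A(M,S).$$
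Serre duality gives a permutation $\tau$ of the simple modules $S_i$ (Proposition 2.2).

**Theorem C.** *Let $A$ be regular, with finite simple modules.*

*(i) Let $P$ be finitely generated projective and let $e\in A$ be an idempotent. The number of $eAe$-submodules of $eP$ whose quotient has prescribed composition factors is an integer polynomial in the numbers $|\operatorname{End}S_i|$. The recursion (2) computes this polynomial from $\tau$, the matrix $\chi(S_i,S_j)$, the multiplicities in $P/\operatorname{rad}P$, and the set of simple modules killed by $e$.*

*(ii) Suppose that $A/\operatorname{rad}A\cong M_d(\mathbb F_q)^m$ and that all $\chi(S_i,S_j)$ vanish, which is automatic if $m=1$. Then the Chan–Lynch formula*
$$\sum_{I}|A/I|^{-s}=\prod_{n\ge1}\prod_{j=1}^d(1-q^{nd-j-nds})^{-m}$$
*holds, where $I$ runs over left ideals of finite index. No homogeneous slice is needed.*

Our closed formulas have two limits. Theorem A does not cover non-split double points or non-Gorenstein singularities. Theorem B does not separate all connected components when $G\not\subset SL_2$. For tame quotient singularities, and for the individual $G$-isotypic pieces, we obtain the recursion but no closed form.

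## 2. Generators and socles

Let $(B,\mathfrak m)$ be a complete noetherian commutative local ring, and let $A$ be a module-finite $B$-algebra with simple modules $S_i$. We work in one of two settings.

* *Arithmetic:* $B/\mathfrak m$ is finite, $q_i=|\operatorname{End}S_i|$, and $\#$ means cardinality.
* *Geometric:* $B$ is a $\mathbb C$-algebra with $B/\mathfrak m=\mathbb C$, $q_i=\mathbb L$, and $\#$ means the class in $K_0(\mathrm{Var}_{\mathbb C})$. Bijective morphisms preserve this class.

For integer vectors $a,k$, let $\left[{a\atop k}\right]=\prod_i\binom{a_i}{k_i}_{q_i}$ be the product of Gaussian binomial coefficients. It is zero unless $0\le k\le a$.

Let $P$ be a finitely generated $A$-module. For a submodule $I$ of finite colength, define three vectors of multiplicities of simple modules:
$$v(I)=[P/I],\qquad s(I)=[\operatorname{soc}(P/I)],\qquad g(I)=[I/\operatorname{rad}I].$$
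A *rule* for $P$ is a function $f$ such that $g(I)=f(v(I),s(I))$ for all such $I$. Put
$$n(v,s)=\#\{I: v(I)=v,\ s(I)=s\}.$$
In the geometric setting this is the class of a constructible subset of a Grassmannian of $P/\mathfrak m^{\sum v_i}P$.

**Proposition 2.1.** *We have $n(0,0)=1$, $n(v,0)=0$ for $v\ne0$, and $n(v,s)=0$ unless $0\le s\le v$. If $P$ has rule $f$, then for $0\le k\le v$,*
$$\sum_s\left[{s\atop k}\right]n(v,s)=\sum_s\left[{f(v-k,s)\atop k}\right]n(v-k,s).\tag{2}$$
*Consequently $n(v,s)$ is given by an integer polynomial in the $q_i$ that depends only on $f$. The polynomial is the same in both settings.*

*Proof.* The first assertions hold because a nonzero module of finite length has nonzero socle.

To prove (2), count pairs $I\subset J\subset P$ with $v(I)=v$ and $J/I\cong\bigoplus S_i^{k_i}$. Given $I$, we choose a submodule of $\operatorname{soc}(P/I)$, which gives the left side. Given $J$, we choose a quotient of $J/\operatorname{rad}J$, which gives the right side. In the geometric setting, the spaces $\operatorname{Hom}(S_i,P/I)$ and $\operatorname{Hom}(J,S_i)$ form vector bundles over suitable strata. Both projections are therefore piecewise products of Grassmann bundles, and the same count applies.

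For $k\neq0$, the left side of (2) is $n(v,k)$ plus terms with $s>k$. The right side involves only the smaller vector $v-k$. So (2) determines $n(v,k)$, without division, by ascending induction on $v$ and descending induction on $k$. ∎

Such incidence correspondences are familiar from Hilbert schemes and quiver varieties; see for instance [N1, NY]. The point here is that they determine the whole count and need no ground field.

**Proposition 2.2.** *Let $A$ be regular and $P$ projective. There is a permutation $\tau$ of the simple modules, independent of $P$, such that $P$ has the rule*
$$g_{\tau i}(I)=s_i(I)+g_{\tau i}(P)-\sum_j v_j(I)\,\chi(S_j,S_{\tau i}).\tag{3}$$

*Proof.* The depth hypothesis gives $\operatorname{Ext}^n(S,A)=0$ for $n<2$ and every left or right module $S$ of finite length. Hence $S\mapsto S^\vee=\operatorname{Ext}^2(S,A)$ is an exact duality between left and right modules of finite length.

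Let $D$ be Matlis duality and put $\tau S=D(S^\vee)$. This is a $B$-linear autoequivalence, so it permutes the simple modules and preserves their endomorphism rings. Dualising a projective resolution of $S$ gives $\operatorname{Ext}^{2-n}(S,M)\cong\operatorname{Tor}_n(S^\vee,M)$. Therefore
$$\operatorname{Ext}^n(M,\tau S)\cong D\operatorname{Ext}^{2-n}(S,M)\tag{4}$$
for every finitely generated $M$.

By (4), $\operatorname{Hom}(S_i,P)=\operatorname{Ext}^1(S_i,P)=0$. So $\operatorname{Hom}(S_i,I)=0$ and $\operatorname{Ext}^1(S_i,I)\cong\operatorname{Hom}(S_i,P/I)$. Applying (4) with $M=I$ gives
$$\chi(I,S_{\tau i})=g_{\tau i}(I)-s_i(I).$$
Additivity of $\chi$ now gives (3). ∎

**Example 2.3.** Let $(O,\mathfrak n)$ be $\mathbb C[[x,y]]$, or a ring as in Theorem B(ii). Then $A=O\rtimes G$ is regular over $O^G$, and $P=O$ is projective. Its submodules are the $G$-stable ideals.

The simple modules are the irreducible representations $S$ of $G$ over $O/\mathfrak n$. The $n$-th term of the minimal projective resolution of $S$ has top
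$$\operatorname{Tor}_n^O(O/\mathfrak n,S)=S\otimes\textstyle\bigwedge^n(\mathfrak n/\mathfrak n^2).$$
So $\chi$, $\tau$ and the rule (3) depend only on the character of $V$. If $G\subset SL(V)$, the rule is
$$g_i=s_i+\delta_{i0}-(v,\alpha_i),\qquad v=\textstyle\sum v_i\alpha_i.\tag{5}$$

By Proposition 2.1, the punctual $G$-fixed Hilbert schemes have classes in $\mathbb Z[\mathbb L]$, also after fixing the representation $O/I$. The same proposition shows that Theorem B(ii) follows from Theorem B(i).

**Lemma 2.4.** *Let $e\in A$ be an idempotent and let $\mathfrak a\subset eP$ be an $eAe$-submodule of finite colength. Put $I_{\mathfrak a}=\{p\in P: eAp\subset\mathfrak a\}$. A submodule $I\subset P$ satisfies $eI=\mathfrak a$ if and only if $A\mathfrak a\subset I\subset I_{\mathfrak a}$. The map $\mathfrak a\mapsto I_{\mathfrak a}$ is a bijection onto the set of finite-colength $I$ such that $s_j(I)=0$ whenever $eS_j=0$.*

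*Proof.* We have $eA\mathfrak a=\mathfrak a=eI_{\mathfrak a}$, and the first assertion follows. If $\mathfrak a\supset\mathfrak m^neP$, then $I_{\mathfrak a}\supset\mathfrak m^nP$, so $I_{\mathfrak a}$ has finite colength. If $eI=\mathfrak a$, then $I_{\mathfrak a}/I$ is the largest submodule of $P/I$ killed by $e$. It vanishes exactly when no simple submodule of $P/I$ is killed by $e$. ∎

*Proof of Theorem C.* Part (i) follows from Propositions 2.1 and 2.2 and Lemma 2.4.

For (ii), suppose first that $m=1$, and let $P_1$ be the indecomposable projective. Take a resolution
$$0\to P_1^{a_2}\to P_1^{a_1}\to P_1^{a_0}\to S\to0.$$
Localise it at a minimal prime of the support of $A$, which is not $\mathfrak m$. Comparing lengths gives $\chi(S,S)=a_0-a_1+a_2=0$.

Now suppose $\chi=0$. The rule for $P=A$ is $g_{\tau i}=s_i+d$. Let $A_l\subset M_l(\mathbb F_q[[x,y]])$ be the ring of matrices that are upper triangular modulo $x$. Its simple modules, indexed by $\mathbb Z/l$, have resolutions
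$$0\to P_{i+1}\to P_{i+1}\oplus P_i\to P_i\to S_i\to0.$$
So $A_l$ is regular, its Euler form vanishes on simple modules, and its permutation is an $l$-cycle.

Form the product of the rings $M_d(A_l)$, with one factor for each cycle of $\tau$. It has the same rule as $A$, and hence the same zeta function. Each factor has a homogeneous slice, so [CL, Theorem 1.1] gives the formula. ∎

The hypothesis on $\chi$ cannot be dropped. For odd $q$, the recursion shows that $\mathbb F_q[[x,y]]\rtimes\{\pm1\}$ has $2q^2+2q+1$ left ideals of colength two, whereas the product would give $2q+3$.

## 3. Proof of Theorem B

Write $\xi_r=e^{2\pi i/r}$. Let $E(\cdot)$ be the Hodge–Deligne polynomial, and put $L=E(\mathbb A^1)$.

The McKay correspondence computes fixed loci with each component weighted by an age. We will choose a generator of $G/N$ for which all these weights are equal.

### 3.1. Two lemmas

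We use Batyrev's theorem [Ba, Theorem 7.5]; see also [Ya]. If a finite group $K$ acts on a smooth quasi-projective variety $M$, freely in codimension one, then the stringy $E$-function of the quotient is
$$E_{\rm st}(M/K)=\sum_{[\eta]}\ \sum_{F\subset M^\eta/Z_K(\eta)}E(F)\,L^{\operatorname{age}(\eta,F)}.\tag{6}$$
Here $[\eta]$ runs over conjugacy classes, $F$ runs over connected components, and the age is taken on the tangent space of $M$. Also, $E_{\rm st}$ is unchanged by proper birational crepant morphisms.

**Lemma 3.1.** *Let a finite group $\widetilde\Gamma$ act linearly on $U$. Let $\Gamma$ be a normal subgroup acting faithfully with determinant one, and suppose that $\widetilde\Gamma/\Gamma$ is cyclic with generator $c$. Let $H\to U/\Gamma$ be a $c$-equivariant projective crepant resolution. Then*
$$\sum_{F\subset H^c}E(F)\,L^{\operatorname{age}(c,F)}=\sum_{[\eta],\ \eta\mapsto c}L^{\dim U^\eta+\operatorname{age}\eta},$$
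*where the right side runs over the conjugacy classes of $\widetilde\Gamma$ lying over $c$.*

*Proof.* Let $r$ be the order of $c$. For $p\ge2$, let $c$ act on $\mathbb C^p$ by the scalar $\xi_r$. The action of $\widetilde\Gamma$ on $U\times\mathbb C^p$ is free in codimension one. So are the actions of $\langle c\rangle$ on $H\times\mathbb C^p$ and on $(U/\Gamma)\times\mathbb C^p$. Hence
$$(H\times\mathbb C^p)/\langle c\rangle\longrightarrow(U\times\mathbb C^p)/\widetilde\Gamma$$
is proper, birational and crepant.

Apply (6) to both sides, and group the terms by the image $c^j$ of the group element, where $1\le j\le r$. The factor $\mathbb C^p$ contributes $L^{pj/r}$. For $j<r$ this comes from the age, and for $j=r$ it comes from the fixed space. We obtain
$$\sum_{j=1}^r a_jL^{pj/r}=\sum_{j=1}^r a'_jL^{pj/r}\qquad(p\ge2),$$
with $a_j$ and $a'_j$ independent of $p$. The Vandermonde determinant gives $a_j=a'_j$.

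The equality $a_1=a_1'$ is the assertion. Indeed, $c$ acts trivially on $H^c$, and a finite linear quotient of $\mathbb C^n$ has Hodge–Deligne polynomial $L^n$. ∎

**Lemma 3.2.** *Let $c$ act on a symplectic vector space of dimension $2k$, with $c^r=1$ and $c^*\omega=\xi_r^{-1}\omega$. Then $\operatorname{age}c=k(1-1/r)$.*

*Proof.* For $0\le j\le r-1$, the form pairs the $\xi_r^j$-eigenspace perfectly with the $\xi_r^{\,r-1-j}$-eigenspace. So the average of $j/r$ over the $2k$ eigenvalues is $(r-1)/2r$. ∎

### 3.2. The $N$-fixed Hilbert schemes

Put $r=[G:N]$. The determinant identifies $G/N$ with the group of $r$-th roots of unity. Let $c$ be the generator with determinant $\xi_r^{-1}$.

Let $H_v$ be the variety of $N$-invariant ideals of $\mathbb C[V]$ whose quotient is the representation $v$. Let $H_v^0\subset H_v$ be the locus supported at the origin.

We use the following standard facts. The variety $H_v$ is nonempty exactly when
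$$v=v(\beta,k):=\beta+\bigl(\tfrac12|\beta|^2+k\bigr)\delta,\qquad\beta\in Q,\ k\ge0.$$
In that case it is smooth and connected of dimension $2k$. For $N=1$ this is Fogarty's theorem. For $N\ne1$, $H_v$ is the quiver variety of the basic representation; see [N2, §1], and [CB] for connectedness.

A $G$-invariant ideal has $\beta\in Q^G$. We prove the following refinement of Theorem B(i).

**Proposition 3.3.** *For every $\beta\in Q^G$,*
$$\sum_{k\ge0}\bigl[(H^0_{v(\beta,k)})^{G}\bigr]\,t^k=\prod_{[b]}\ \prod_{j\in\mathbb Z,\ j>\operatorname{age}b}\bigl(1-\mathbb L^{j-1}t^{\,r(j-\operatorname{age}b)}\bigr)^{-1}.$$

*Proof.* By Example 2.3 all coefficients lie in $\mathbb Z[\mathbb L]$, so it suffices to compute Hodge–Deligne polynomials.

The variety $H_{v(\beta,0)}$ is a single point. It is fixed by $G$ and by dilations, so it is a subscheme $\Sigma$ supported at the origin. This settles $k=0$. Now fix $k\ge1$ and put $H=H_{v(\beta,k)}\subset\operatorname{Hilb}^n(V)$.

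*Step 1: $H$ is a crepant resolution of $\operatorname{Sym}^k(V/N)$.* The unions of $\Sigma$ with $k$ distinct nonzero $N$-orbits form a family of dimension $2k$, so they are dense in $H$. Consider the finite injective map
$$\operatorname{Sym}^k(V/N)\to\operatorname{Sym}^nV,\qquad (x_1,\dots,x_k)\mapsto\operatorname{length}(\Sigma)[0]+\sum_{i}\sum_{b\in N}[bx_i].$$
It is the normalisation of its image, and the Hilbert–Chow morphism maps $H$ onto that image. Since $H$ is normal, we obtain a projective birational morphism
$$\pi:H\to\operatorname{Sym}^k(V/N).$$
It is equivariant for $G/N$ and for dilations, and $\pi^{-1}(0)=H^0$.

The form $dx\wedge dy$ induces a symplectic form on $\operatorname{Hilb}^n(V)$ [Be], which $b\in GL(V)$ multiplies by $\det b$. Since $N$ preserves it, its restriction $\omega$ to $H$ is symplectic. Moreover $c^*\omega=\xi_r^{-1}\omega$.

The source and target of $\pi$ both have trivial canonical class. The discrepancy is thus a principal exceptional divisor, hence zero. So $\pi$ is crepant.

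*Step 2: reduction to conjugacy classes.* Put $U=V^k$ and $\Gamma=N\wr S_k$, and let
$$\widetilde\Gamma=\{(b_1,\dots,b_k;\sigma)\in G\wr S_k:\ \det b_1=\dots=\det b_k\}.$$
Then $U/\Gamma=\operatorname{Sym}^k(V/N)$ and $\widetilde\Gamma/\Gamma=G/N$.

The ages of an element and its inverse add up to the codimension of the fixed space. So Lemma 3.2 gives, for each component $F$ of $H^c=H^G$,
$$\operatorname{age}(c^{-1},F)=2k-\dim F-k(1-1/r).$$
Similarly $\dim U^\eta+\operatorname{age}\eta^{-1}=2k-\operatorname{age}\eta$. Lemma 3.1, applied to the generator $c^{-1}$, now gives
$$\sum_{F}E(F)L^{-\dim F}=\sum_{[\eta],\ \eta\mapsto c}L^{k(1-1/r)-\operatorname{age}\eta}.\tag{7}$$

Dilations preserve $F$ and contract $U/\Gamma$ to the origin, and $\pi|_F$ is proper. By the usual contraction argument [Sl, §4.3], restriction to $F^0=F\cap H^0$ is an isomorphism on cohomology. Since $F$ is smooth and $F^0$ is projective, Poincaré duality shows that $E(F^0)$ is obtained from $E(F)L^{-\dim F}$ by inverting both variables. So (7) becomes
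$$E\bigl((H^0)^G\bigr)=\sum_{[\eta],\ \eta\mapsto c}L^{\operatorname{age}\eta-k(1-1/r)}.\tag{8}$$

*Step 3: enumeration.* If $\eta$ lies over $c$, then $\widetilde\Gamma=\Gamma\langle\eta\rangle$. So the conjugacy class of $\eta$ is its orbit under $\Gamma$.

Consider an $m$-cycle of $\eta$ with entries $b_1,\dots,b_m$, all in the coset $c$. Its cycle product $b=b_m\cdots b_1$ has determinant $\xi_r^{-m}$, and every element of $G$ with this determinant occurs.

Conjugating by $N^m$, we can make $b_1,\dots,b_{m-1}$ equal to a fixed lift of $c$. It follows that the $N^m$-orbits correspond to the $N$-conjugacy classes of $b$. Rotating the cycle conjugates $b$ by $b_1$, which generates $G/N$. Hence the classes in (8) correspond to multisets of pairs $(m,[b])$ with $\sum m=k$, where $[b]$ is a conjugacy class of $G$ and $\det b=\xi_r^{-m}$.

On the summand $V^m$ belonging to such a cycle, the eigenvalues of $\eta$ are all the $m$-th roots of the eigenvalues of $b$. The age there is $\operatorname{age}b+m-1$. So the cycle contributes
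$$\operatorname{age}b+m-1-m(1-1/r)=j-1,\qquad j:=\operatorname{age}b+m/r,$$
to the exponent in (8). The conditions $m\ge1$ and $\det b=\xi_r^{-m}$ say exactly that $j$ is an integer greater than $\operatorname{age}b$. Summing over multisets gives the product. ∎

The length of a subscheme in $H_{v(\beta,k)}$ is $\dim\beta+|N|(\frac12|\beta|^2+k)$. Setting $t=T^{|N|}$ and summing over $\beta\in Q^G$ proves Theorem B(i), and hence (ii).

### 3.3. The global formula

Stratify $X/G$ by the stabiliser $G_x$ and its tangent representation, treating isolated points as separate strata. By [GLM, Theorem 1], the series in (iii) is a product over the strata $Y$. The factor for $Y$ is the series in (i) for $G_x$, evaluated at $T^{[G:G_x]}$ and raised to the power $[Y]$. The power is taken in the standard power structure on $K_0(\mathrm{Var}_{\mathbb C})$, for which
$$(1-\mathbb L^iT^m)^{-[Y]}=\mathcal Z_Y(\mathbb L^iT^m).$$

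On a stratum of positive dimension, $G_x$ is trivial or is a cyclic reflection group. In both cases $\Theta_{G_x}=1$ and the elements of $G_x$ have distinct ages. So the part of $I_a$ over $Y$ maps bijectively to $Y$ if $G_x$ has an element of age $a$, and is empty otherwise.

Over a point stratum, $I_a$ has one point for each conjugacy class of age $a$ in $G_x$.

Since $\mathcal Z$ is multiplicative over stratifications, (iii) follows. ∎

## 4. Proof of Theorem A

Nakajima [N2] compared the Hilbert scheme of a Kleinian singularity with the orbifold Hilbert scheme, using a map whose fibres are quiver varieties of finite type. We use the same comparison, in a form valid for any split $R$. The new step is a signed weight whose sum over every fibre is exactly $1$.

Let $\alpha_0,\dots,\alpha_\ell$ be the affine simple roots of type $\Delta$. Let $\theta$ be the highest root, and put $\delta=\alpha_0+\theta$.

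### 4.1. A noncommutative resolution

**Lemma 4.1.** *Let $R$ be a split rational double point with residue field $\mathbb F$. There are a module-finite $R$-algebra $A$ and an idempotent $e\in A$ with the following properties.*

1. *$eAe=R$, and $A/AeA$ has finite length.*
2. *The simple $A$-modules are $S_0,\dots,S_\ell$. They are one-dimensional over $\mathbb F$, and $eS_j=0$ exactly when $j\ge1$.*
3. *$P=Ae$ has the rule (5).*

*Proof.* The construction is Van den Bergh's [VdB]. We include the argument because $R$ need not contain a field.

Let $E_1,\dots,E_\ell\subset Y$ be the exceptional curves. We use the following facts about rational singularities [Ar; Li, §§12, 14]. Degrees on the $E_j$ identify $\operatorname{Pic}Y$ with $\mathbb Z^\ell$. Line bundles with nonnegative degrees are globally generated. The scheme-theoretic closed fibre $Z$ is the fundamental cycle, whose coefficients are those of $\theta$, and $R\Gamma(\mathcal O_Z)=\mathbb F$. Also, $H^2$ vanishes on coherent sheaves, so $H^1$ is right exact.

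*A tilting bundle.* Let $\mathcal L_j$ be the line bundle of degree $\delta_{ij}$ on $E_i$. A minimal set of generators of the $R$-module $H^1(\mathcal L_j^{-1})$ defines an extension
$$0\to\mathcal O_Y^{d_j}\to\mathcal M_j\to\mathcal L_j\to0.$$
Put $\mathcal M_0=\mathcal O_Y$ and $\mathcal M=\bigoplus_{j=0}^\ell\mathcal M_j$. By construction $\operatorname{Ext}^1(\mathcal M,\mathcal O_Y)=0$. Since $\mathcal M$ is globally generated, it follows that $\operatorname{Ext}^{>0}(\mathcal M,\mathcal M)=0$.

Suppose a coherent sheaf $\mathcal F$ has $R\operatorname{Hom}(\mathcal M,\mathcal F)=0$. Then $R\Gamma(\mathcal F)=R\Gamma(\mathcal F\otimes\mathcal L_j^{-1})=0$ for all $j$. The first vanishing forces $\mathcal F$ to be supported on $Z$. Its generic length along $E_j$ is $\chi(\mathcal F)-\chi(\mathcal F\otimes\mathcal L_j^{-1})=0$. So $\mathcal F$ has finite length and no sections, and is therefore zero.

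The hypercohomology spectral sequence has only two nonzero columns, so the same conclusion holds for complexes. Thus $\mathcal M$ is a tilting bundle. With $A=\operatorname{End}(\mathcal M)^{\rm op}$, we get an equivalence
$$R\operatorname{Hom}(\mathcal M,-):D^b(\operatorname{coh}Y)\to D^b(\operatorname{mod}A).$$

Let $e$ be the projection onto $\mathcal M_0$. Then $eAe=R$. Away from the closed point, $A$ is locally a matrix algebra and $e$ has rank one. This proves (1).

*The simple modules.* For $j\ge1$, the complex $R\operatorname{Hom}(\mathcal M_i,\mathcal O_{E_j}(-1)[1])$ is $\mathbb F$ if $i=j$ and zero otherwise. So $\mathcal O_{E_j}(-1)[1]$ corresponds to a simple module $S_j$.

We claim that $R\operatorname{Hom}(\mathcal M_j,\mathcal O_Z)=0$ for $j\ge1$. A nonzero map $\mathcal L_j\to\mathcal O_Z$ would send some global section to a nonzero element of $H^0(\mathcal O_Z)=\mathbb F$. It would then be surjective, which is impossible on $E_j$. Moreover, the connecting map
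$$\mathbb F^{d_j}\to H^1(\mathcal L_j^{-1}|_Z)=H^1(\mathcal L_j^{-1})\otimes_R\mathbb F$$
is bijective by minimality. This proves the claim. So $\mathcal O_Z$ corresponds to a simple module $S_0$ with $eS_0=\mathbb F$.

The Grothendieck group of sheaves supported on $Z$ is generated by the $\mathcal O_{E_j}(-1)$ and one rational point. It is isomorphic to the Grothendieck group of finite-length $A$-modules. So there are no further simple modules, which proves (2).

*The rule.* By adjunction, $\omega_Y$ has degree zero on every $E_j$, so it is trivial. Serre duality on $Y$ therefore gives (4) with $\tau=1$, and the proof of Proposition 2.2 applies.

For complexes supported on $Z$, the Euler form is minus the intersection number of the support cycles. The cycles of $S_0$ and $S_j$ are $Z$ and $-E_j$. Hence $\chi(S_i,S_j)=(\alpha_i,\alpha_j)$, and (3) becomes (5). ∎

### 4.2. An identity for quiver varieties of finite type

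Let $\lambda\in Q$ be dominant. On the index set $\{1,\dots,\ell\}$, with all $q_j=q$, consider the rule
$$g_j=s_j+(\lambda-v,\alpha_j).\tag{9}$$
Let $L_{\lambda,\mu}(q)=\sum_s n(\lambda-\mu,s)$ be the polynomial that Proposition 2.1 attaches to it.

Let $\varepsilon$ denote the sign character. For $\mu\in Q$, define
$$\varphi(\mu)=\begin{cases}\varepsilon(u)\,q^{|\mu|^2/2-\psi(\gamma)}&\text{if }\mu+\rho=u(\rho+\kappa\gamma)\text{ with }u\in W,\ \gamma\in Q,\\0&\text{otherwise.}\end{cases}$$
The pair $(u,\gamma)$ is unique when it exists. Indeed $(\rho,\theta)=h-1<\kappa$, so $\rho$ lies in the interior of the fundamental alcove of $W\ltimes\kappa Q$.

**Proposition 4.2.** *For every dominant $\lambda\in Q$, we have $\sum_\mu\varphi(\mu)L_{\lambda,\mu}(q)=1$.*

*Proof. Step 1: $L_{\lambda,\mu}$ is a Poincaré polynomial.* Let $\Pi$ be the complex preprojective algebra of type $\Delta$, and put $P_\lambda=\bigoplus_j(\Pi e_j)^{(\lambda,\alpha_j)}$. We check that $P_\lambda$ has the rule (9).

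Let $M=P_\lambda/I$ have dimension vector $v$. The simple right module $S'_j$ has a projective resolution beginning
$$e_j\Pi\to\bigoplus_{i\sim j}e_i\Pi\to e_j\Pi\to S_j'\to0.$$
Tensoring with $M$ gives the complex $M_j\to\bigoplus_{i\sim j}M_i\to M_j$. Its homology groups have dimensions $s_j(I)$, $t_1$ and $t_0$, where $t_n=\dim\operatorname{Tor}_n(S_j',M)$. Hence $s_j(I)-t_1+t_0=(v,\alpha_j)$. The Tor sequence of $0\to I\to P_\lambda\to M\to0$ gives $g_j(I)=(\lambda,\alpha_j)+t_1-t_0$. Together these give (9).

The variety of such $I$ is Nakajima's Lagrangian quiver variety $\mathfrak L(v,\lambda)$ [Lu, Sh]. It is projective, and its inclusion in the smooth quiver variety is a homotopy equivalence [N1]. So its cohomology is pure. By Proposition 2.1 its class is $L_{\lambda,\lambda-v}(\mathbb L)$. Therefore
$$L_{\lambda,\mu}(q)=\sum_i b_{\mu,i}\,q^i,\qquad b_{\mu,i}=\dim H_{2i}(\mathfrak L(\lambda-\mu,\lambda)).$$

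*Step 2: these Betti numbers form a Demazure character.* By Kodera–Naoi [KN, Theorem 1.2], $b_{\mu,i}$ is the multiplicity of the weight $\mu$ in degree $\frac12(|\lambda|^2-|\mu|^2)-i$ of the local Weyl module of highest weight $\lambda$ for the current algebra.

By Fourier–Littelmann [FL, Theorem 7], this graded module is a Demazure module in the basic representation $L(\Lambda_0)$. Its generator has weight $\Lambda_0+\lambda-\frac12|\lambda|^2\delta$, and raising the degree by one adds $\delta$.

The Demazure character formula [Ku, Theorem 8.2.9] therefore gives indices $i_1,\dots,i_p\in\{0,\dots,\ell\}$ such that
$$\sum_{\mu,i}b_{\mu,i}\,e^{\Lambda_0+\mu-(|\mu|^2/2+i)\delta}=D_{i_1}\cdots D_{i_p}\,e^{\Lambda_0}.\tag{10}$$
Here $\sigma_i$ is the simple reflection and
$$D_if=\frac{f-e^{-\alpha_i}\sigma_if}{1-e^{-\alpha_i}}.$$

*Step 3: a functional invariant under the $D_i$.* Let $\widehat W$ be the affine Weyl group and put $\hat\rho=h\Lambda_0+\rho$. Define a linear map $\Phi$, from the span of the $e^\nu$ with $\nu\in\Lambda_0+Q+\mathbb Z\delta$ to $\mathbb Z[q^{\pm1}]$, by
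$$\Phi(e^\nu)=\varepsilon(w)\,q^n\quad\text{if }\ \nu+\hat\rho=w(\Lambda_0+\hat\rho)-n\delta\ \text{ with }w\in\widehat W,\ n\in\mathbb Z,$$
and by $\Phi(e^\nu)=0$ otherwise.

Write $w=ut_\gamma$, with $u\in W$ and $t_\gamma$ the translation by $\gamma\in Q$. The standard formula for translations gives
$$w(\Lambda_0+\hat\rho)=\kappa\Lambda_0+u(\rho+\kappa\gamma)-\psi(\gamma)\delta.\tag{11}$$
So $\Phi$ is well defined, and
$$\Phi\bigl(e^{\Lambda_0+\mu-(|\mu|^2/2+i)\delta}\bigr)=\varphi(\mu)\,q^i.$$

The involution $f\mapsto e^{-\alpha_i}\sigma_if$ sends $e^\nu$ to $e^{\sigma_i(\nu+\hat\rho)-\hat\rho}$, so it changes the sign of $\Phi$. It fixes
$$D_if-f=\frac{f-\sigma_if}{e^{\alpha_i}-1}.$$
Hence $\Phi(D_if)=\Phi(f)$.

Now apply $\Phi$ to (10). The left side becomes $\sum_\mu\varphi(\mu)L_{\lambda,\mu}(q)$, and the right side becomes $\Phi(e^{\Lambda_0})=1$. ∎

### 4.3. Counting ideals

Let $R$ have residue field $\mathbb F_q$, and take $A$, $e$ and $P$ from Lemma 4.1. For $I\subset P$ of finite colength, $eI$ is an ideal of $eP=R$ of colength $v_0(I)$. Put
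$$\operatorname{wt}I=v_0(I)\delta-v(I)\in Q.$$
By (5),
$$g_j(I)-s_j(I)=(\operatorname{wt}I,\alpha_j)\qquad(j\ge1).\tag{12}$$

Fix an ideal $\mathfrak a\subset R$ of finite colength, and put $\lambda=\operatorname{wt}I_{\mathfrak a}$. By Lemma 2.4, $s_j(I_{\mathfrak a})=0$ for $j\ge1$. So $\lambda$ is dominant by (12).

The submodules $I$ with $eI=\mathfrak a$ correspond to the submodules of $I_{\mathfrak a}/A\mathfrak a$, which is a module of finite length over $A/AeA$. For $j\ge1$ we have $\operatorname{Hom}(A\mathfrak a,S_j)=0$ and $\operatorname{Hom}(S_j,P/I_{\mathfrak a})=0$. Hence
$$\operatorname{Hom}(I/A\mathfrak a,S_j)=\operatorname{Hom}(I,S_j),\qquad\operatorname{Hom}(S_j,I_{\mathfrak a}/I)=\operatorname{Hom}(S_j,P/I).$$
Also $\operatorname{wt}I=\lambda-[I_{\mathfrak a}/I]$. So (12) says that $I_{\mathfrak a}/A\mathfrak a$ has the rule (9).

By Proposition 2.1, exactly $L_{\lambda,\mu}(q)$ of these $I$ have weight $\mu$. Proposition 4.2 now gives
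$$\sum_{I:\ eI=\mathfrak a}\varphi(\operatorname{wt}I)=1.$$
Summing over all ideals $\mathfrak a$, we obtain
$$Z_R(T)=\sum_{I\subset P}\varphi(\operatorname{wt}I)\,T^{v_0(I)}.\tag{13}$$

Let $N\subset SL_2(\mathbb C)$ be the group of type $\Delta$. The module $P$ has the same rule as the $\mathbb C[[x,y]]\rtimes N$-module $\mathbb C[[x,y]]$. Its submodules are therefore counted by Proposition 3.3, with $G=N$, $\beta=-\mu$ and $\mathbb L=q$. The group $N$ has one conjugacy class of age $0$ and $\ell$ classes of age $1$. So
$$\sum_{I:\ \operatorname{wt}I=\mu}T^{v_0(I)}=\frac{T^{|\mu|^2/2}}{\prod_{n\ge1}(1-q^{n-1}T^n)(1-q^nT^n)^\ell}.$$
Substituting in (13) gives
$$Z_R(T)=\frac{\sum_{\mu\in Q}\varphi(\mu)\,T^{|\mu|^2/2}}{\prod_{n\ge1}(1-q^{n-1}T^n)(1-q^nT^n)^\ell}.\tag{14}$$

With $z=qT$ and $\nu=\rho+\kappa\gamma$, the numerator of (14) is
$$\sum_{\gamma\in Q}q^{-\psi(\gamma)}\sum_{u\in W}\varepsilon(u)\,z^{|\nu-u\rho|^2/2}.$$
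We have $\frac12|\nu-u\rho|^2=\frac12|\nu-\rho|^2+(\nu,\rho-u\rho)$. By the Weyl denominator formula, the inner sum is
$$z^{\kappa^2|\gamma|^2/2}\prod_{\alpha>0}(1-z^{(\nu,\alpha)}).$$
This proves Theorem A for finite residue fields.

Finally, let $R$ be the complex Kleinian singularity. By Lemma 2.4, $I\mapsto eI$ is a bijective morphism onto the punctual Hilbert scheme of length $n$ from the disjoint union of the strata $(v,s)$ with $v_0=n$ and $s_1=\dots=s_\ell=0$. Only the finitely many vectors $v=n\delta+\beta$ with $|\beta|^2\le2n$ occur.

By Proposition 2.1, the class of this Hilbert scheme is therefore an integer polynomial in $\mathbb L$. The value of that polynomial at $q$ is the number of ideals of colength $n$ in any split rational double point of type $\Delta$ over $\mathbb F_q$. Such points exist for infinitely many $q$, by reduction of the complex one. So the formula just proved determines the polynomial. ∎

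## 5. Two consequences

**Corollary 5.1** (conjectured in [GNS], first proved in [N2]). *For $N\subset SL_2(\mathbb C)$ of type $\Delta$,*
$$\sum_n\chi_{\rm top}\bigl(\operatorname{Hilb}^n(\mathbb C^2/N)\bigr)T^n=\prod_{n\ge1}(1-T^n)^{-\ell-1}\sum_{\mu\in Q}\xi_{h+1}^{(\rho,\mu)}\,T^{|\mu|^2/2}.$$

*Proof.* The smooth locus has Euler characteristic zero, so the left side is (14) at $q=1$. Put
$$J(\nu)=\sum_{u\in W}\varepsilon(u)\,e^{2\pi i(u\nu,\rho)/\kappa}.$$
This function is anti-invariant under $W\ltimes\kappa Q$. The denominator formula gives $J(\rho)\ne0$, since every positive root has height less than $\kappa$.

The only point of $\rho+Q$ in the open fundamental alcove is $\rho$, because $Q$ contains no nonzero minuscule weight. Hence $J(\mu+\rho)=\varphi(\mu)|_{q=1}\,J(\rho)$ for all $\mu\in Q$.

For any finite $W$-stable set $\Omega\subset Q$, we have
$$\sum_{\mu\in\Omega}J(\mu+\rho)=J(\rho)\sum_{\mu\in\Omega}\xi_\kappa^{(\rho,\mu)}.$$
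Apply this to the sets $\Omega=\{\mu:|\mu|^2=2n\}$. ∎

**Corollary 5.2.** *The punctual Hilbert scheme of $n$ points on a Kleinian singularity has dimension at most $n$. Its number of $n$-dimensional irreducible components is the coefficient of $z^n$ in*
$$\prod_{i=1}^{\ell}\prod_{k>m_i}(1-z^k)^{-1},$$
*where $m_1,\dots,m_\ell$ are the exponents of $\Delta$.*

This product is the vacuum character of the principal $W$-algebra of type $\Delta$.

*Proof.* The weight $\Lambda_0+\hat\rho$ is strictly dominant, so (11) shows that $\psi(\gamma)>0$ for $\gamma\ne0$. Thus Theorem A expresses $Z_R$ as a series in $z=qT$ with coefficients in $\mathbb Z[q^{-1}]$. This gives the bound on the dimension.

The $n$-dimensional components are counted by setting $q^{-1}=0$, which leaves
$$\prod_{k\ge1}(1-z^k)^{-\ell}\prod_{\alpha>0}(1-z^{(\rho,\alpha)}).$$
The number of positive roots of height $k$ equals the number of exponents $m_i\ge k$, and the formula follows. ∎
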